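\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{model}{Model}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\I}{\mathbf 1}

\title{\bf The kinetics of asynchronous ballistic annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Asynchronous ballistic annihilation is defined as follows: place particles on $\Z$, give each of them a fixed direction by tossing a fair coin, and let it jump in that direction at rate one. Two particles that meet both disappear. Ben-Naim, Redner and Krapivsky predicted in 1996 that the density decays like $t^{-3/4}$, which is faster than for either ballistic or diffusive motion alone. We prove that the density lies between two constant multiples of $t^{-3/4}$. The proof rests on an exact identity: in a system of geometric length, what escapes to the left is independent of what escapes to the right. We obtain it by adapting to random trajectories the induction on boundary constraints that Broutin and Marckert devised for colliding bullets.
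\end{abstract}

\section{Introduction}

\subsection{Motivation and model of interest}

Particles travel along a line, half of them in each direction, and any two that meet annihilate. How many are left at time $t$? If the speed is exactly constant, the density is of order $t^{-1/2}$ \cite{EF,BF}. If the particles diffuse without drift, the order is again $t^{-1/2}$ \cite{BG,Ar}. Ben-Naim, Redner and Krapivsky \cite{BRK} argued that the two mechanisms together produce a new exponent, namely $3/4$. The purpose of this paper is to prove their prediction for the following model, which is the continuous-time form of the asynchronous update rule simulated in \cite{BRK,BLL}.

\begin{model}[{\sc Asynchronous ballistic annihilation}]
Fix $p\in(0,1]$. Independently, each site of $\Z$ starts with a \emph{left-mover} with probability $p/2$, starts with a \emph{right-mover} with probability $p/2$, and is empty otherwise. A particle is labelled by its starting site. Particle $x$ jumps one step in its own direction at the times of a Poisson process $N_x$ of rate one, and these processes are independent. When a particle jumps onto an occupied site, both particles die, whatever their directions. Denote by $\rho(t)$ the probability that the origin is occupied at time $t$.
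\end{model}

\subsection{Main results and discussion}

Throughout, $c$ and $C$ denote positive constants that depend only on $p$ and may change from line to line. Our main result is the following.

\begin{theo}\label{theo:main}
For every $p\in(0,1]$ and all $t\ge1$,
\[c\,t^{-3/4}\le\rho(t)\le C\,t^{-3/4}.\]
\end{theo}

It was also predicted in \cite{BRK} that the survivors form domains of like-moving particles on a second scale, of order $t$. This part is elementary. Let $\omega(t)$ be the probability that, at time $t$, the origin holds a left-mover whose right neighbour is a right-mover.

\begin{pro}\label{pro:domains}
For all large $t$, we have $c/t\le\omega(t)\le C/t$. Hence the mean number $\rho(t)/(2\omega(t))$ of particles in a domain is of order $t^{1/4}$.
\end{pro}

\begin{rem}
(a) The exponent $3/4$ was obtained in \cite{BRK} from scaling arguments and simulations. Further evidence, and a description of the survivors as a fractal set of dimension $1/2$ between the scales $\sqrt t$ and $t$, are given in \cite{BLL}; see \cite{BL} for a review. We know of no earlier rigorous upper bound beyond the $O(t^{-1/2})$ given by comparison with coalescing walks.

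(b) We do not prove that $t^{3/4}\rho(t)$ converges. We also use the fact that a particle never steps against its direction, so the variant with drifted Brownian motions is not covered.
\end{rem}

Theorem~\ref{theo:main} is deduced from an identity for finite systems. For an interval $I\subset\Z$, \emph{the system $I$} is the process started with only the particles whose labels lie in $I$; they still move on the whole of $\Z$. We write $\P_n$ and $\E_n$ for the system $[1,n]$, which is empty when $n=0$.

A living left-mover is \emph{exposed} if no living right-mover lies to its left. A living right-mover is \emph{exposed} if no living left-mover lies to its right. The \emph{left record} $\cL$ of a finite system is the set of triples $(x,\tau_x,N_x)$, where $x$ ranges over the left-movers that are ever exposed and $\tau_x$ is the first time at which $x$ is exposed. In a record, labels are counted from the left end of the interval, starting at~$1$. The \emph{right record} $\cR$ is defined by reflection, so $\cL$ and $\cR$ have the same law.

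\begin{theo}\label{theo:indep}
For all bounded measurable functions $\varphi,\psi$ and all $0\le z<1$,
\[\sum_{n\ge0}z^n\,\E_n[\varphi(\cL)\psi(\cR)]=(1-z)\Big(\sum_{n\ge0}z^n\,\E_n[\varphi(\cL)]\Big)\Big(\sum_{n\ge0}z^n\,\E_n[\psi(\cR)]\Big).\]
In other words, if the length of the system equals $n$ with probability $(1-z)z^n$, then the two records are independent.
\end{theo}

The law of each record depends on the order of the collisions in a complicated way. Nevertheless, some probabilities can be computed. Broutin and Marckert \cite{BM} showed that an even number $n$ of bullets with generic, randomly ordered speeds and delays all annihilate with probability $q_n(0)=2^{-n}\binom n{n/2}$. The same number appears here.

\begin{cor}\label{cor:vanish}
If $p=1$ and $n$ is even, all the particles of the system $[1,n]$ eventually die with probability $(1+q_n(0))/2$.
\end{cor}

\subsection{Discussion}

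The heuristic for the exponent is short. Diffusion leaves a bounded number of particles in each block of length $\sqrt t$. The drift then brings $\sqrt t$ such blocks into contact, and an excess of order $t^{1/4}$ remains on a length $t$. Three facts stand in the way of making this a proof.

\begin{itemize}
\item \emph{There is no monotonicity.} Adding a particle can kill a given particle, but it can also save it by removing its killer.
\item \emph{The usual tools are missing.} The parity duality for annihilating walks needs all particles to move in the same way. The random walk representation of the two-speed model needs the excess of right-movers to be conserved. Here neither condition holds.
\item \emph{The two mechanisms act simultaneously.} Each is expected to remove a positive fraction of the particles between times $t$ and $2t$. An argument that loses a constant factor at each scale therefore loses the exponent.
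\end{itemize}

An exact identity avoids this loss, and the method for finding one comes from \cite{BM}. To show that the number of surviving bullets has a law that does not depend on the geometry, Broutin and Marckert count configurations subject to a constraint along a boundary segment \cite[Section~4]{BM}. They single out the first trajectory that violates the constraint, and observe that what remains is a smaller system with a new constraint of the same kind. We use this induction with an arbitrary function of the left record as the constraint. The new observation is that the reduction never affects the other end of the system.

For constant speeds $\pm1$, the statement corresponding to Theorem~\ref{theo:indep} is the Wiener--Hopf factorization of simple random walk \cite[Chapter XII]{Fe}. The conditional independence of the two sides of a surviving trajectory, which we also use, goes back to Piasecki \cite{Pi}. Exact identities for three constant speeds were found by Haslegrave, Sidoravicius and Tournier \cite{HST}. Haslegrave and Tournier \cite{HT} extended them in the spirit of \cite{BM}. None of these results treats random trajectories.

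\subsection{Structure of the proof and plan of the paper}

Section~\ref{sec:prelim} collects elementary facts, and Section~\ref{sec:indep} proves Theorem~\ref{theo:indep}. Its main consequence is a comparison between scales: any event concerning the left record is at least $\sqrt{J/t}$ times as likely in a system of mean length $t$ as in one of mean length $J\le t$. We use this with $J$ of order $\sqrt t$.

For the upper bound (Section~\ref{sec:upper}), the comparison shows that a group of survivors is the last one in its domain with probability at least of order $t^{-1/4}$. A domain has only one last group, so it cannot contain too many groups.

For the lower bound (Section~\ref{sec:lower}), we build survivors by gluing two systems. The left one lets no right-mover escape. The right one emits an odd number of left-movers, late enough that they do not catch up with the left one. Theorem~\ref{theo:indep} bounds both probabilities from below. It also cancels the unknown number of places at which the gluing could have been made. Proposition~\ref{pro:domains} and Corollary~\ref{cor:vanish} are proved in Section~\ref{sec:rest}.

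\section{Notation, preliminaries and geometric considerations}\label{sec:prelim}

We use Chernoff bounds for Poisson processes without further comment.

\subsection{Particle clocks and site clocks}

The construction in the introduction uses \emph{particle clocks}. The \emph{virtual trajectory} of particle $x$ is $x\pm N_x(s)$, according to its direction. For each $t$, a given edge has positive probability of being crossed by no virtual trajectory before time $t$. By ergodicity, every system then splits into finite pieces up to time $t$, and so is well defined. Living particles keep their order. With particle clocks, systems on disjoint intervals are independent. The union of two adjacent systems evolves as their juxtaposition until they \emph{meet}, that is, until a living particle of each occupies the same site.

One may instead use \emph{site clocks}. Each site carries a left clock and a right clock, which are independent Poisson processes of rate one. When the left (right) clock of a site rings, the left-mover (right-mover) at that site, if there is one, jumps. The labelled process of any one system has the same law under both constructions, so we may choose either of them to estimate a probability.

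With site clocks, let $Y^-_x$ be the walk that starts at $x$ and steps to the left whenever the left clock of its current site rings. Define $Y_x^+$ by reflection. A left-mover $x$ follows $Y_x^-$ while it lives. The walks $Y^-_x$ stay ordered and coalesce when they meet.

For $x\le y$, the difference $D=Y^-_y-Y^-_x$ is a symmetric simple random walk of rate two, absorbed at $0$. In particular, two adjacent walks are still distinct at time $t$ with probability at most $C/\sqrt t$. By optional stopping, for any stopping time $\zeta$ and any event $A$ determined at time $0$,
\begin{equation}\label{eq:stop}
\P\big(A,\ |D(t\wedge\zeta)-D(0)|\ge d\big)\le\frac2{d^2}\int_0^t\P(A,\ \zeta>s)\,ds .
\end{equation}

\begin{lem}\label{lem:influence}
With site clocks, the labelled configuration on $(-\infty,Y_k^-(s))$ at time $s$ is determined by the initial state of the sites $<k$ and the clocks of the sites $\le k$.
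\end{lem}
\begin{proof}
The walk $Y_k^-$ uses only clocks of sites $\le k$. A particle could enter the region only by a jump to the left from the site $Y^-_k(s)$. At such a time $Y_k^-$ makes the same jump, so the target site leaves the region. A particle that jumps out of the region leaves its site empty, whatever it finds.
\end{proof}

For $0\le n\le\infty$, let $f_n(t)$ be the probability that, in the system $(-\infty,n]$, the origin starts with a left-mover that is alive at time $t$. Translation invariance and symmetry give $\rho(t)=2f_\infty(t)$. The next lemma bounds the effect of the right end.

\begin{lem}\label{lem:end}
For all $n\ge0$ and $t>0$,
\[|f_n(t)-f_\infty(t)|\le\frac2{(n+1)^2}\int_0^tf_\infty(s)\,ds .\]
\end{lem}
\begin{proof}
Run the systems $(-\infty,n]$ and $\Z$ with the same site clocks. Suppose that particle $0$ is a left-mover, and let $\zeta$ be its time of death in the system $\Z$. By Lemma~\ref{lem:influence}, it has the same status in both systems until $Y_0^-$ and $Y^-_{n+1}$ meet. If its status differs at time $t$, these walks have therefore met by time $t\wedge\zeta$. Now apply \eqref{eq:stop} with $d=n+1$.
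\end{proof}

\subsection{Exposed particles}

We record three facts, which also hold after reflection.
\begin{enumerate}
\item[(E1)] An exposed left-mover stays exposed while it lives, and can collide only with another exposed left-mover. Indeed, each of its neighbours is either an exposed left-mover or a right-mover on its right. Consequently the left record determines the positions and deaths of the left-movers after their exposure.
\item[(E2)] In the system $I$, a living left-mover located to the left of $I$ is exposed, because right-movers never go there.
\item[(E3)] In a finite system, $|\cL|+|\cR|$ has the parity of the initial number $\nu$ of particles. Indeed, a right-mover and a left-mover to its right cannot both live forever. So the particles that are never exposed all die, and by (E1) they die in pairs. If $|\cL|$ is odd, then by (E1) some left-mover lives forever.
\end{enumerate}

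\section{Independence of the two ends}\label{sec:indep}

\subsection{Proof of Theorem~\ref{theo:indep}}

We use particle clocks, and decompose according to the smallest label in the left record.

Let $\Gamma_k$ be the event that, in the system $[1,k]$, particle $k$ is a left-mover and is the only left-mover ever exposed. On $\Gamma_k$, let $\tau$ be its exposure time. At time $\tau$ it is the only living particle of that system. For $1\le k\le n$, let $\cL'$ and $\cR'$ be the records of the system $(k,n]$. Let $M_k$ be the event that this system meets the virtual trajectory of $k$ during $[0,\tau]$. By (E1) and (E2), $M_k$ is determined by $\cL'$, $N_k$ and $\tau$.

As long as particle $k$ is alive, it separates the systems $[1,k]$ and $(k,n]$, and a meeting of the two would kill it. Moreover, whether a left-mover is exposed depends only on the particles with smaller labels. It follows that
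\[\{\text{the smallest label in $\cL$ is }k\}=\Gamma_k\setminus M_k .\]

On this event, the system $(k,n]$ is unperturbed up to time $\tau$. From then on, it differs from the system $[1,n]$ only through the addition of the exposed left-mover $k$. By (E1), this has no effect on the right-movers or on the unexposed left-movers. We draw two conclusions.
\begin{itemize}
\item \emph{The right record is unchanged}: $\cR=\cR'$. The right-movers of $[1,k)$ do not contribute to it, since they die while $k$ is alive to their right.
\item \emph{The left record is a function of $\cL'$ and of the data of the sites $1,\dots,k$.} It consists of $k$, with time $\tau$, and of the particles $x$ of $\cL'$ that have not died in the system $(k,n]$ by time $\tau$, with times $\max(\tau_x,\tau)$. Write it as $F_k(\cL')$.
\end{itemize}
Hence
\[\varphi(\cL)\psi(\cR)=\varphi(\varnothing)\psi(\cR)+\sum_{k=1}^n\I_{\Gamma_k\setminus M_k}\big(\varphi(F_k(\cL'))-\varphi(\varnothing)\big)\psi(\cR').\]
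In the $k$th term, integrate over the data of the sites $1,\dots,k$, which are independent of $(\cL',\cR')$. We obtain bounded measurable functions $\varphi_k$, \emph{depending neither on $n$ nor on $\psi$}, such that
\begin{equation}\label{eq:peel}
\E_n[\varphi(\cL)\psi(\cR)]=\varphi(\varnothing)\,\E_n[\psi(\cR)]+\sum_{k=1}^n\E_{n-k}[\varphi_k(\cL)\psi(\cR)] .
\end{equation}

Define recursively $\alpha_0(\varphi)=\varphi(\varnothing)$ and $\alpha_j(\varphi)=\sum_{k=1}^j\alpha_{j-k}(\varphi_k)$. By induction on $n$, for all $\varphi$ at once, \eqref{eq:peel} gives
\[\E_n[\varphi(\cL)\psi(\cR)]=\sum_{j=0}^n\alpha_j(\varphi)\,\E_{n-j}[\psi(\cR)] .\]
The choice $\psi=1$ shows that $\sum_{j\le n}\alpha_j(\varphi)=\E_n[\varphi(\cL)]$. Thus the $\alpha_j(\varphi)$ are bounded, and $\sum_j\alpha_j(\varphi)z^j=(1-z)\sum_nz^n\E_n[\varphi(\cL)]$. The theorem follows on taking generating functions. \qed

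\subsection{A comparison between scales}

Let $\Phi(z)=\sum_nz^n\E_n[\varphi(\cL)]$. Theorem~\ref{theo:indep} with $\psi=\varphi$ reads
\begin{equation}\label{eq:square}
(1-z)\,\Phi(z)^2=\sum_{n\ge0}z^n\,\E_n[\varphi(\cL)\varphi(\cR)] .
\end{equation}
If $\varphi\ge0$, the coefficients on the right are non-negative. This proves the following.

\begin{cor}\label{cor:mono}
If $\varphi\ge0$, then $\sqrt{1-z}\;\Phi(z)$ is non-decreasing on $[0,1)$.
\end{cor}

\section{Counting survivors: the upper bound}\label{sec:upper}

Let $m(t,J)=\sum_{0\le n<J}f_n(t)$. This is the expected number of left-movers with labels in $(-J,0]$ that are alive at time $t$ in the system $(-\infty,0]$. We prove the following statement, whose second part is needed for the lower bound.

\begin{pro}\label{pro:upper}
For all $t>0$ and all integers $J\ge1$,
\[f_\infty(t)\le Ct^{-3/4}\qquad\text{and}\qquad m(t,J)\le Jf_\infty(t)+Ct^{-1/4}.\]
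\end{pro}

It is a consequence of a recursive inequality.

\begin{lem}\label{lem:rec}
If $t\ge2$ and $J$ is an integer with $\sqrt t\le J\le t$, then
\[m(2t,J)\le C\,\frac{J^{3/2}}t+\frac2{J^2}\int_0^tm(s,J)\,ds .\]
\end{lem}

\subsection{Proof of Lemma~\ref{lem:rec}}

Call particle $i$ \emph{marked} if it is a left-mover alive at time $t$ and if, at that time, every living particle that has label $>i$ and is located in $(-\infty,i]$ lies within distance $2J$ of it. Let $a_n$ be the probability that, in the system $(-\infty,n]$, particle $0$ is marked and is alive at time $2t$.

\medskip\noindent(i) {\sc Marked particles are few.}
Use site clocks. By translation, $a_n$ is the probability that particle $-n$ is marked and alive at time $2t$ in the system $(-\infty,0]$. Let $B$ be a block of $\lceil t/2\rceil$ consecutive non-positive labels. Outside an event of probability $Ce^{-ct}$, we have $Y^-_j(t)\le j-t/2$ for all $j\in B$. If $i<j$ are two marked particles of $B$, then $j$ is located in $(-\infty,i]$ at time $t$, and hence within distance $2J$ of $i$. So the marked particles of $B$ lie in an interval of length $2J$ at time $t$.

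Condition on the past at time $t$. The marked particles of $B$ that are still alive at time $2t$ follow distinct coalescing walks started from this interval. Their expected number is therefore at most $1+CJ/\sqrt t$. Thus $\sum_{-n\in B}a_n\le CJ/\sqrt t$, and summing over blocks gives
\begin{equation}\label{eq:few}
\sum_{n\ge0}(1-1/t)^na_n\le CJ/\sqrt t .
\end{equation}

\medskip\noindent(ii) {\sc Change of scale.}
Use particle clocks. Particle $0$ is marked and alive at time $2t$ in the system $(-\infty,n]$ if and only if the following three conditions hold:
\begin{itemize}
\item it is a left-mover alive at time $2t$ in the system $(-\infty,0]$;
\item the system $[1,n]$ does not meet its trajectory during $[0,2t]$;
\item the particles of the system $[1,n]$ located in $(-\infty,0]$ at time $t$ are within distance $2J$ of it.
\end{itemize}
By (E1) and (E2), these conditions involve the system $[1,n]$ only through its left record. Integrating over the system $(-\infty,0]$, we find that $a_n=\E_n[\varphi(\cL)]$ for a function $0\le\varphi\le1$ that does not depend on $n$. Corollary~\ref{cor:mono} and \eqref{eq:few} now give
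\[\sum_{n<J}a_n\le4\sum_{n\ge0}(1-1/J)^na_n\le4\sqrt{J/t}\,\sum_{n\ge0}(1-1/t)^na_n\le CJ^{3/2}/t .\]

\medskip\noindent(iii) {\sc Unmarked particles.}
Let $n<J$, and use site clocks for the system $(-\infty,n]$. Suppose that $0$ is a left-mover that is alive at time $t$ but not marked. Then some left-mover with label in $[1,n]$ is more than $2J$ to its right. So $D=Y_n^--Y_0^-$ satisfies $D(t)-D(0)>J$. Applying \eqref{eq:stop} with the time of death of particle $0$, we get
\[f_n(2t)\le a_n+\frac2{J^2}\int_0^tf_n(s)\,ds .\]
Summing over $n<J$ completes the proof. \qed

\subsection{Proof of Proposition~\ref{pro:upper}}

Let $M(t)$ be the smallest number $M\ge1$ such that
\begin{equation}\label{eq:M}
f_\infty(s)\le Ms^{-3/4}\quad\text{and}\quad m(s,\lceil\sqrt s\,\rceil)\le Ms^{-1/4}
\end{equation}
for all $0<s\le t$. It is finite and non-decreasing in $t$. Let $s\le t$, and apply Lemma~\ref{lem:end} to the terms $f_n(s)$ with $n\ge\lceil\sqrt s\,\rceil$. For every $J$, this gives
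\begin{equation}\label{eq:mJ}
m(s,J)\le Jf_\infty(s)+9M(t)s^{-1/4}.
\end{equation}
So it suffices to show that $M(t)$ is bounded.

Let $K\ge2$, $t\ge4K^2$ and $J=\lceil K\sqrt t\,\rceil$. In this proof the constants $C$ do not depend on $K$. By \eqref{eq:mJ}, we have $m(s,J)\le10M(t)Js^{-3/4}$ for $s\le t$. Lemma~\ref{lem:rec} then yields
\[m(2t,\lceil\sqrt{2t}\,\rceil)\le m(2t,J)\le\big(CK^{3/2}+80M(t)/K\big)\,t^{-1/4}.\]
Next, average Lemma~\ref{lem:end} over $J/2\le n<J$. Since $f_\infty$ is non-increasing,
\[f_\infty(2t)\le\frac3J\,m(2t,J)+\frac{16}{J^2}\int_0^tf_\infty(s)\,ds\le C\big(K^{3/2}+M(t)/K\big)\,t^{-3/4}.\]
Thus \eqref{eq:M} holds at $s=2t$ with the constant $CK^{3/2}+CM(t)/K$. Fix $K$ so that $C/K\le1/2$. Then
\[M(2t)\le\max\big\{M(8K^2),\ CK^{3/2}+M(t)/2\big\}\qquad\text{for all }t\ge4K^2,\]
and so $M$ is bounded. \qed

\section{Building survivors: the lower bound}\label{sec:lower}

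\subsection{Ends from which nothing escapes}

For an integer $r\ge0$, let $A_r$ be the event that no left-mover among the first $r$ sites of the system is ever exposed. Let $\tilde A_r$ be the reflected event, which concerns the right-movers among the last $r$ sites. Let $b(r)$ be the probability of $A_r$ for the system $[1,\infty)$, and set
\[H(r)=\sum_{n=0}^r\P_n(\cL=\cR=\varnothing).\]
The function $b$ is non-increasing, $H$ is non-decreasing, and $b(0)=H(0)=1$. We shall not need to know the size of $H$.

\begin{lem}\label{lem:local}
Let $r\ge1$ and $n\ge24r$. Then
\[|\P_n(A_r)-b(r)|+|\P_n(A_r\cap\tilde A_r)-b(r)^2|\le Ce^{-cn}.\]
If $p<1$, then also $\big|\E_n[\I_{A_r\cap\tilde A_r}(-1)^\nu]\big|\le Ce^{-cn}$.
\end{lem}
\begin{proof}
Use site clocks and let $k=\lfloor n/3\rfloor$. The event $\{Y_r^-(n/6)\le0,\ Y^-_{k+1}(n/6)>r\}$ depends only on the clocks of the sites $\le k+1$, and has probability at least $1-Ce^{-cn}$. On this event, by (E2), every left-mover with label $\le r$ is dead or exposed at time $n/6$. So $A_r$ can be read from the configuration on $(-\infty,r]$ up to that time.

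By Lemma~\ref{lem:influence}, outside an event of probability $Ce^{-cn}$, the event $A_r$ is therefore the same for the systems $[1,n]$ and $[1,\infty)$, and coincides with an event determined by the data of the sites $\le k+1$. Likewise, $\tilde A_r$ coincides, up to the same error, with an event determined by the data of the sites $\ge n-k$. This proves the first bound. The second follows by integrating over the sites in between, each of which contributes a factor $1-2p$.
\end{proof}

\begin{lem}\label{lem:b}
There is a constant $\Lambda$ such that, for all large $r$:
\begin{enumerate}
\item[(i)] $b(r)\ge c\sqrt{H(r)/r}$;
\item[(ii)] with $z=1-1/(\Lambda r)$,
\[\sum_{n\ge0}z^n\,\P_n(A_r,\ |\cL|\text{ is odd})\ \ge\ \frac14\sum_{n\ge0}z^n\,\P_n(A_r)\ \ge\ c\,r\,b(r).\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $b=b(r)$, $R=24r$, $u_n=\P_n(A_r)$ and $v_n=\P_n(A_r\cap\tilde A_r)$. Let $U$ and $V$ be the generating functions of $(u_n)$ and $(v_n)$, and put
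\[T=\sum_{n<R}u_n,\qquad S=\sum_{n<R}v_n\ \ge\ H(r)\ \ge\ 1 .\]

(i) By \eqref{eq:square}, $V=(1-z)U^2$. Writing $U=b/(1-z)+U_0$ and $V=b^2/(1-z)+V_0$, this becomes $V_0=2bU_0+(1-z)U_0^2$. By Lemma~\ref{lem:local} we may let $z\uparrow1$, and we find
\[S-Rb^2=2b(T-Rb)+O(e^{-cr}).\]
Since $S\ge1$, it follows that $S\le4bT$ for large $r$. On the other hand, at $z=1-1/R$,
\[T^2\le16\,U(z)^2=16R\,V(z)\le16R\,(2S+Rb^2)\le128\,RbT+16R^2b^2 .\]
Hence $T\le CRb$ and $S\le Crb^2$. This proves (i). In particular $b\ge c/\sqrt r$, so errors of size $e^{-cr}$ are negligible compared with $b^2$.

(ii) Let $\Lambda\ge24$ and $z=1-1/(\Lambda r)$. The terms with $n\ge R$ show that $U(z)\ge\Lambda rb/5$ for large $r$. Let $O(z)=\sum_nz^n\E_n[\I_{A_r}(-1)^{|\cL|}]$. By \eqref{eq:square} and (E3),
\[(1-z)\,O(z)^2=\sum_{n\ge0}z^n\,\E_n\big[\I_{A_r\cap\tilde A_r}(-1)^\nu\big].\]
The terms with $n<R$ contribute at most $S$. If $p<1$, the other terms contribute $O(e^{-cr})$, by Lemma~\ref{lem:local}. If $p=1$, then $\nu=n$, the terms alternate in sign, and they contribute at most $b^2+O(e^{-cr})$. Therefore $|O(z)|\le C\sqrt\Lambda\,rb$, with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that $|O(z)|\le U(z)/2$. The sum to be estimated equals $(U(z)-O(z))/2$, which is then at least $U(z)/4$.
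\end{proof}

\subsection{Gluing two systems}

Let $t$ and $h$ be integers, with $t$ large and $16\sqrt t\le h\le t$. No constant in this subsection depends on $t$ or $h$. Put
\[z=1-\frac1{\Lambda h}\qquad\text{and}\qquad g(s)=\min(0,\ h/2-s).\]
The curve $x+g(s)$ will keep two systems apart. For $x\le0$, we define two events.
\begin{itemize}
\item $E_x$ concerns the system $(-\infty,x]$. It requires that no right-mover with label $>x-4t$ is ever exposed, and that at each time $s\le t$ all living particles are in $(-\infty,x+g(s)]$.
\item $E'_x$ concerns the system $(x,0]$. It requires that no left-mover with label $\le x+h$ is ever exposed, that the number of exposed left-movers is odd, and that at each time $s\le t$ all living particles are in $(x+g(s),\infty)$.
\end{itemize}

\begin{lem}\label{lem:pieces}
We have
\[\P(E_x)\ge b(4t)-\frac C{h^2}\sum_{k=0}^tb(k)-Ce^{-ct}\qquad\text{and}\qquad\sum_{n\ge0}z^n\,\P(E'_{-n})\ge c\,h\,b(h).\]
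\end{lem}
\begin{proof}
Each event concerns a single system, so we may use site clocks.

\medskip\noindent\emph{The left system.} Take $x=0$, and let $\zeta$ be the first time at which a right-mover with label $>-4t$ is exposed. By reflection, $\P(\zeta=\infty)=b(4t)$. At time $s$, all living left-movers are in $(-\infty,Y_0^-(s)]$. On $\{\zeta=\infty\}$, so are the living right-movers with labels $>-4t$, since each has a left-mover on its right. The other right-movers stay in $(-\infty,Y^+_{-4t}(t)]$ up to time $t$, and $Y^+_{-4t}(t)\le-2t$ except with probability $Ce^{-ct}$.

Apart from this exception, $E_0$ can fail on $\{\zeta=\infty\}$ only if the martingale $Y_0^-(s)+s$ exceeds $h/2$ by time $t$. Stop this martingale at $\zeta$ and apply Doob's inequality. The probability of such a failure is then at most
\[\frac4{h^2}\int_0^t\P(\zeta>s)\,ds .\]
Let $s\le t$ and $k=\lfloor s/2\rfloor$. If $\zeta>s$ and $Y^+_{1-k}(s)\ge1$, then by (E2) all right-movers with labels $>-k$ have died without being exposed. Hence $\P(\zeta>s)\le b(k)+Ce^{-cs}$. Since $b(0)=1$, the integral is at most $C\sum_{k\le t}b(k)$. This proves the first bound.

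\medskip\noindent\emph{The right system.} Translate it to $[1,n]$. On $A_h$, by (E2), every living particle located in $(-\infty,0]$ is a left-mover with label $>h$. So the condition on positions can fail only if the martingale
\[W(s)=Y^-_{h+1}(s)+s-(h+1)\]
goes below $-h/2$ by time $t$.

Let $A'\supset A_h$ be the event that no left-mover with label $\le h$ is exposed by time $2h$. Then $\P_n(A'\setminus A_h)\le\P(Y_h^-(2h)>0)\le Ce^{-ch}$. The probability that $|W|$ exceeds $h/4$ by time $2h$ is also at most $Ce^{-ch}$. The increments of $W$ after time $2h$ are independent of $A'$. They exceed $h/4$ in absolute value by time $t$ with probability at most $16t/h^2\le1/16$. Therefore
\[\P(E'_{-n})\ge\P_n(A_h,\ |\cL|\text{ is odd})-\tfrac1{16}\P_n(A_h)-Ce^{-ch}.\]
The second bound follows from Lemma~\ref{lem:b} with $r=h$.
\end{proof}

\begin{pro}\label{pro:glue}
There are constants $C_1,C_2$ such that, for all large integers $t$ and all integers $h$ with $16\sqrt t\le h\le t$,
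\begin{equation}\label{eq:glue}
\sqrt{\frac h{H(h)}}\;\bigg(b(4t)-\frac{C_1}{h^2}\sum_{k=0}^tb(k)\bigg)\le C_2\big(hf_\infty(t)+t^{-1/4}\big).
\end{equation}
\end{pro}
\begin{proof}
Use particle clocks. Call $x\le0$ a \emph{cut} if $E_x$ and $E'_x$ both hold. These events are independent, and $\P(E_x)=\P(E_0)$. Let $w=\lfloor h/4\rfloor$. For $i\ge0$, let $Z_i$ be the number of cuts $x$ with $iw\le-x<(i+1)w$.

\medskip\noindent(i) {\sc A cut produces a survivor.}
If $x$ is a cut, the systems $(-\infty,x]$ and $(x,0]$ do not meet up to time $t$. By (E3), the system $(-\infty,0]$ then has a living left-mover at time $t$ with label in $(x,0]$. Proposition~\ref{pro:upper} gives
\begin{equation}\label{eq:survivor}
\P(Z_i>0)\le m(t,(i+1)w)\le(i+1)hf_\infty(t)+Ct^{-1/4}.
\end{equation}

\medskip\noindent(ii) {\sc Nothing escapes from between two close cuts.}
Suppose that $x<y$ are cuts with $y-x\le w$. Suppose also that some particle of the system $(x,y]$ is exposed, and let $\tau$ be the first time at which this happens. By (E2), the particles of this system stay in $(x,y]$ up to time $\tau$.

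Assume first that $\tau\le h/2$. Up to time $\tau$, the system $(-\infty,x]$ stays in $(-\infty,x]$ by $E_x$, and the system $(y,0]$ stays in $(y,\infty)$ by $E'_y$. So the three systems do not meet up to time $\tau$. If the particle exposed at time $\tau$ is a left-mover, it is also exposed in the system $(x,0]$, which contradicts $E'_x$. If it is a right-mover, it is also exposed in the system $(-\infty,y]$, which contradicts $E_y$.

Hence $\tau>h/2$. In that case some particle of $(x,y]$ has made fewer than $h/4$ jumps by time $h/2$, an event of probability at most $Ce^{-ch}$. Since systems on disjoint intervals are independent, we conclude that
\[\P(x\text{ and }y\text{ are cuts})\le\P(E_x)\;\P_{y-x}(\cL=\cR=\varnothing)\;\P(E'_y)+Ce^{-ch}.\]
Summing over $x$ and $y$ gives $\E[Z_i^2]\le2H(h)\,\E[Z_i]+Ce^{-ch}$.

\medskip\noindent(iii) {\sc The second moment method.}
Apply the inequality $\I_{\{Z>0\}}\ge2Z/\lambda-Z^2/\lambda^2$ with $\lambda=2H(h)$. It yields
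\[\P(Z_i>0)\ge\frac{\E[Z_i]}{2H(h)}-Ce^{-ch}.\]
Multiply by $z^{iw}$ and sum over $i$. We have $\sum_i(i+1)z^{iw}\le C$, while Lemma~\ref{lem:pieces} gives
\[\sum_{i\ge0}z^{iw}\,\E[Z_i]\ge\P(E_0)\sum_{n\ge0}z^n\,\P(E'_{-n})\ge c\,\P(E_0)\,h\,b(h).\]
Together with \eqref{eq:survivor}, this shows that
\[\P(E_0)\,\frac{h\,b(h)}{H(h)}\le C\big(hf_\infty(t)+t^{-1/4}\big).\]
By Lemma~\ref{lem:b}(i), $hb(h)/H(h)\ge c\sqrt{h/H(h)}$. Inserting the bound on $\P(E_0)$ from Lemma~\ref{lem:pieces} gives \eqref{eq:glue}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}

The upper bound is contained in Proposition~\ref{pro:upper}. For the lower bound we use \eqref{eq:glue} twice. Combined with the upper bound on $f_\infty$, it first controls the error term $\sum_{k\le t}b(k)$. It then gives the result.

\medskip\noindent(i) {\sc The error term.}
Fix $K\ge16$ with $9C_1/K^2\le1/2$, and put $h_t=\lceil K\sqrt t\,\rceil$. Let $G(t)$ be the smallest number $G\ge1$ such that $b(k)\le G\sqrt{H(h_k)/k}$ for $1\le k\le t$. Since $H$ is non-decreasing,
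\begin{equation}\label{eq:sumb}
\sum_{k=0}^tb(k)\le3G(t)\sqrt{t\,H(h_t)} .
\end{equation}
Apply \eqref{eq:glue} with $h=h_t$, and use $f_\infty(t)\le Ct^{-3/4}$. For large $t$ we get
\[b(4t)\le\Big(\frac{3C_1}{K^2}\,G(t)+C\Big)\sqrt{\frac{H(h_t)}t}.\]
For $4t\le k<4t+4$, we have $b(k)\le b(4t)$ and $H(h_t)/t\le9H(h_k)/k$. Consequently $b(k)\le(G(t)/2+C)\sqrt{H(h_k)/k}$ for these $k$. It follows that $G(4t+3)\le G(t)/2+C$ for all $t$, after enlarging $C$ to cover small $t$. So $G$ is bounded. By \eqref{eq:sumb}, for large $t$,
\begin{equation}\label{eq:sumb2}
\sum_{k=0}^tb(k)\le C_3\sqrt{t\,H(t)} .
\end{equation}

\medskip\noindent(ii) {\sc Conclusion.}
By Lemma~\ref{lem:b}(i), there is $c_4>0$ such that $b(4t)\ge c_4\sqrt{H(t)/t}$ for large $t$. Fix $K'\ge16$ so large that
\[C_1C_3/K'^2\le c_4/2\qquad\text{and}\qquad c_4\sqrt{K'}\ge4C_2,\]
and take $h=\lceil K'\sqrt t\,\rceil$. By \eqref{eq:sumb2}, the bracket on the left of \eqref{eq:glue} is at least $\frac{c_4}2\sqrt{H(t)/t}$. Since $H(h)\le H(t)$, we obtain
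\[2C_2\,t^{-1/4}\le\frac{c_4}2\sqrt{\frac ht}\le C_2\big(hf_\infty(t)+t^{-1/4}\big).\]
Thus $f_\infty(t)\ge t^{-1/4}/h\ge t^{-3/4}/(2K')$ for all large integers $t$. As $\rho=2f_\infty$ is non-increasing, the lower bound extends to all $t\ge1$. \qed

\section{Remaining proofs}\label{sec:rest}

\subsection{Proof of Proposition~\ref{pro:domains}}

Consider a left-mover whose right neighbour at time $t$ is a right-mover. If it has made at least $t/2$ jumps, it is followed by a gap of length at least $t/2$. Such left-movers therefore have density at most $2/t$. The left-movers that have made fewer than $t/2$ jumps have density at most $e^{-ct}$. This proves the upper bound.

For the lower bound, use site clocks, and let $\ell$ be an odd integer in $[9t,10t]$. Let $\kappa_x$ be $1$ or $-1$ according as the number of jumps across the edge $\{x,x+1\}$ up to time $t$ is even or odd. If $\nu_s$ is the number of particles in $(0,\ell]$ at time $s$, then
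\[(-1)^{\nu_t}=\kappa_0\,\kappa_\ell\,(-1)^{\nu_0}.\]
By Lemma~\ref{lem:influence} and its reflection, outside an event of probability $Ce^{-ct}$, the sign $\kappa_0$ is determined by the data of the sites $\le3t$, and $\kappa_\ell$ by those of the sites $\ge\ell-3t$. So $\E[(-1)^{\nu_t}]$ is $o(1)$ if $p<1$, and is $-(\E\kappa_0)^2+o(1)$ if $p=1$. In both cases $\P(\nu_t>0)\ge1/2-o(1)$.

By symmetry, at time $t$ the interval $(0,\ell]$ contains a left-mover with probability at least $1/4-o(1)$. With the same probability, $(2\ell,3\ell]$ contains a right-mover. By Lemma~\ref{lem:influence} again, these two events are independent up to an error $o(1)$. When both occur, some left-mover in $(0,3\ell]$ has a right-mover as its right neighbour. Hence $3\ell\,\omega(t)\ge1/16-o(1)$. The claim on the size of the domains follows from Theorem~\ref{theo:main}. \qed

\subsection{Proof of Corollary~\ref{cor:vanish}}

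Take $\varphi(\cL)=(-1)^{|\cL|}$ in \eqref{eq:square}. By (E3), $(1-z)\Phi(z)^2=1/(1+z)$. Since $\Phi(0)=1$, we get $\Phi(z)=(1-z^2)^{-1/2}$. So $\E_n[(-1)^{|\cL|}]=q_n(0)$ for even $n$. By the recurrence of simple random walk, at most one particle of each direction lives forever. For even $n$, the numbers $|\cL|$ and $|\cR|$ have the same parity. Therefore all particles die exactly when $|\cL|$ is even, which has probability $(1+q_n(0))/2$. \qed

\end{document}
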